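\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Ex}[thm]{Example}
\newtheorem{NN}[thm]{}
\numberwithin{equation}{section}

\newcommand{\CA}{$C^*$-algebra}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\kk}{\mathfrak{K}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Aff}{\mathit{Aff}}
\newcommand{\res}{\mathrm{res}}

\title{Extensions by $\Z$-stable $C^*$-algebras\\ -- Traces and $KK$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a separable amenable \CA\ and let $B$ be a non-unital, $\sigma$-unital, exact, $\Z$-stable \CA. We show that two extensions of $A$ by $B$ are unitarily equivalent, after adding zero summands, if and only if they agree on the lower semicontinuous traces of $M(B)/B$ and an ideal-related $KK$-class vanishes. Every element of the $KK$-group in question occurs. We assume neither simplicity nor a condition on the scale of $B$, neither fullness nor pure infiniteness of the extensions, and no Universal Coefficient Theorem. If $B$ has real rank zero and $A$ is unital and satisfies the UCT, then unital full extensions are determined up to weak unitary equivalence by $KK(A,M(B)/B)$ and tracial states.
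\end{abstract}

\section*{Introduction}

Brown, Douglas and Fillmore \cite{BDF} classified the essential extensions of $C(X)$ by the compact operators. Their theory depends on the pure infiniteness of the Calkin algebra, and so do its non-stable successors. Let $A$ be separable and amenable, and let $B$ be a non-unital, $\sigma$-unital simple \CA\ with continuous scale. Lin \cite{Li} proved that $KL(A,M(B)/B)$ determines the essential extensions of $A$ by $B$ up to approximate unitary equivalence. Gabe, Lin and Ng \cite{GLN} replaced this by unitary equivalence and $KK(A,M(B)/B)$. Ng and Wang treated purely infinite corona algebras that need not be simple \cite{NW1}, and then strongly $\mathcal O_\infty$-stable extensions with large complement \cite{NW2}. They use Kirchberg's ideal-related $KK$-theory and Gabe's classification theorem \cite{Ga2}. To our knowledge \cite{NW2} is the most general result so far.

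All the extensions covered by these theorems are purely infinite, in the sense that the Busby invariant sends positive elements to properly infinite ones. This is a real restriction. Even the corona algebra of a simple AF-algebra is purely infinite only when the scale is quasicontinuous \cite{KNZ}. It may have tracial states, and then $KK$-theory and ideals together fail to determine an extension (see \ref{Extr}).

In this paper we remove the restriction for every exact $\Z$-stable $B$. The first invariant of an extension $\phi$ is the map $\tau\mapsto\tau\circ\phi$ on all lower semicontinuous traces of $M(B)/B$. It assigns an ideal of $M(B)/B$ to each ideal of $A$, and so defines an ideal-related group $KK_\phi(A,M(B)/B)$. Our main result, Theorem \ref{Main}, is a bijection
$$
\{\text{extensions with the same traces as }\phi\}/\!\sim\ \longrightarrow\ KK_\phi(A,M(B)/B),
$$
valid for \emph{every} extension $\phi$. Here $\sim$ is unitary equivalence after adding zero summands. If $B$ is simple with continuous scale and $\phi$ is essential, the group is $KK(A,M(B)/B)$ and the statement is that of \cite{GLN}. For purely infinite extensions the group is the usual ideal-related one. In general, finite and infinite behaviour may occur together in different subquotients. As an application, let $B$ also have real rank zero and let $A$ be unital, simple and satisfy the UCT. Then $KK(A,M(B)/B)$ and tracial states determine all unital essential extensions, whatever the scale of $B$ (see \ref{RR0}).

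Two limits of the result should be noted. We do not determine which maps between trace cones come from extensions. Also, for purely infinite extensions, \cite{Li,GLN,NW2} do not need $B$ to be exact or $\Z$-stable. For general extensions neither assumption can be omitted (see \ref{Exsharp}).

The proof draws on several known ideas. Dividing by a trace-kernel ideal is the method of Schafhauser \cite{Sc} and of \cite{CGSTW}. We apply it to the relative commutant of the extension, which is unital and sees all the unbounded traces at once. The use of free semicircular elements to replace a long family by a short one comes from Haagerup \cite{Ha} and Ozawa \cite[Section 4]{Oz}. Lemma \ref{Lsame} is a convex form of weak uniqueness theorems such as that of \cite{CGNN}, and Section 5 is a version of Paschke duality \cite{Pa}. The cone of all lower semicontinuous traces is also the invariant in the recent classification \cite{OA1} of Razak--Jacelon stabilizations, where there is no $K$-theory. That result is not used here.

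The sections are arranged in the following way.

\smallskip\noindent Section 1: Preliminaries\\
We define the invariants and state the results that we quote.

\smallskip\noindent Section 2: Sequences in $M(B)/B$\\
Approximate solutions of certain quadratic equations are turned into exact ones.

\smallskip\noindent Section 3: Approximate intertwiners\\
The approximate solutions are found by passing to the second dual.

\smallskip\noindent Section 4: The relative commutant of an extension\\
We study its traces, its projections and its trace-kernel ideal.

\smallskip\noindent Section 5: $KK_\phi(A,M(B)/B)$\\
This group is identified with $K_0$ of the trace-kernel ideal.

\smallskip\noindent Section 6: ${\bf Ext}_\phi(A,B)$\\
The main theorem is proved.

\smallskip\noindent Section 7: Full extensions and examples\\
We make the invariant explicit for full extensions and test the hypotheses.

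\section{Preliminaries}

The conventions below are in force except in Example \ref{Exsharp}.

1) $A$ is a separable amenable (nuclear) \CA. $B$ is a non-unital, $\sigma$-unital exact \CA\ with $B\cong B\otimes\Z$, where $\Z$ is the Jiang--Su algebra. We write $Q=M(B)/B$, and $\pi$ for the quotient map. Tensor products are minimal. The algebra $D_\infty=\ell^\infty(D)/c_0(D)$ contains $D$ as the constant sequences.

2) An \emph{extension} is a homomorphism $\phi:A\to M_k(Q)$ for some $k\ge1$, that is, the Busby invariant of an extension of $A$ by $M_k(B)$. We write $\phi^{(m)}$ for the direct sum of $m$ copies of $\phi$. We write $\phi\sim\psi$ if there is a contractive rectangular matrix $v$ over $Q$ with
$$
v\phi(a)v^*=\psi(a),\qquad v^*\psi(a)v=\phi(a)\qquad(a\in A).
$$
For a contraction $v$ this is equivalent to $\psi(a)v=v\phi(a)$, $v^*v\phi(a)=\phi(a)$ and $vv^*\psi(a)=\psi(a)$ for all $a$. Lift $v$ to a contraction and take its unitary dilation. This shows that $\phi\sim\psi$ exactly when $\phi\oplus0$ and $\psi\oplus0$, for suitable zero matrices, are conjugate by the image of a unitary matrix over $M(B)$. For unital $\phi,\psi:A\to Q$, the relation is conjugacy by a unitary of $Q$, that is, weak unitary equivalence.

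3) A \emph{trace} on $Q$ is a lower semicontinuous tracial weight $\tau:Q_+\to[0,\infty]$. It need not be densely finite, and it is extended to matrices without normalization. $T(D)$ denotes the tracial state space of a unital \CA\ $D$. Two extensions \emph{have the same traces} if $\tau\circ\phi=\tau\circ\psi$ for every trace $\tau$. Each ideal gives a trace which is $0$ on it and $\infty$ elsewhere. Hence $\phi(a)$ and $\psi(a)$ then generate the same ideal for every $a$.

4) A \emph{family} is a finite sequence $v=(v_i)$ of elements, or of matrices of one size. We put
$$
\|v\|_c=\Big\|\sum_i v_i^*v_i\Big\|^{1/2},\qquad \|v\|_r=\Big\|\sum_i v_iv_i^*\Big\|^{1/2}.
$$
We abbreviate $\sum_iv_i^*bv_i$ to $\sum v^*bv$, and similarly for other sums. A sequence of families $v^{(n)}$ \emph{asymptotically intertwines} $\phi$ with $\psi$ if it is bounded in both norms and $\psi(a)v^{(n)}-v^{(n)}\phi(a)\to0$ in both norms, for all $a\in A$.

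\begin{Def}\label{Dneg}
Let $\phi$ be an extension. A completely positive map $\rho:A\to M_m(Q)$ is \emph{negligible} (for $\phi$) if, for every trace $\tau$ and every $a\in A_+$,
$$
\tau(\phi(a))<\infty\ \Longrightarrow\ \tau(\rho(a))=0 .
$$
For an ideal $I$ of $A$, let $J_\phi(I)$ consist of those $y\in Q$ such that $\tau(y^*y)=0$ whenever $\tau\circ\phi$ is densely finite on $I$. This is an ideal of $Q$ which increases with $I$. The map $\rho$ is negligible if and only if $\rho(I)\subset M_m(J_\phi(I))$ for all $I$.

Let $KK_\phi(A,Q)$ be the group of homotopy classes of countably generated Kasparov $(A,Q)$-modules $(\E,\lambda,F)$ in which every map $a\mapsto\langle\xi,\lambda(a)\xi\rangle$ is negligible. Homotopies must satisfy this condition in each fibre. This is Kirchberg's group $KK(\mathrm{Prim}(A);A,Q)$ for the action $I\mapsto J_\phi(I)$; see \cite[Chapter 12]{Ga2}. It depends only on the traces of $\phi$.
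\end{Def}

\begin{NN}\label{Pasch}
By a \emph{module} we mean a countably generated Hilbert $Q$-module $\E$ with a nondegenerate action $\lambda$ of $A$ whose coefficient maps, as above, are negligible. Put
\begin{align*}
\D(\E)&=\{T\in\mathcal L(\E):[T,\lambda(A)]\subset\K(\E)\},\\
\D_0(\E)&=\{T\in\mathcal L(\E):T\lambda(A)+\lambda(A)T\subset\K(\E)\}.
\end{align*}
In the definition of $KK_\phi$ one may restrict to nondegenerate actions. One may also replace homotopy by operator homotopy and addition of degenerate cycles. See \cite[18.3.6 and 18.5.3]{Bl} and \cite[Chapter 12]{Ga2}. (The proofs only form submodules, countable sums, and tensor products of a homotopy with representations of $C[0,1]$. These operations preserve negligibility.) By adding a degenerate cycle, one can make the even and odd parts of a cycle equal. Thus, as usual, $KK_\phi(A,Q)$ is the inductive limit of the groups $K_1(\D(\E)/\D_0(\E))$ under the maps $F\mapsto F\oplus1$.
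\end{NN}

\begin{NN}\label{Quoted}
We quote the following results.

(a) Let $l_1,l_2,\dots$ be the generating isometries of $\mathcal O_\infty$. Let $s_i=l_i+l_i^*$ and $\C=C^*(1,s_1,s_2,\dots)$, an exact \CA. Then $\C$ embeds into an ultrapower $\Z_\omega$ \cite[Theorem 4.1]{Oz}. The embedding is unital because $\Z_\omega$ has no nontrivial projections.

(b) Every separable subalgebra of $Q$ commutes with a unital copy of $\Z$ in $Q$ \cite[Theorem A]{FS}.

(c) In a unital $\Z$-stable \CA, $(n+1)[x]\le n[y]$ implies $[x]\le[y]$ for Cuntz classes \cite[Theorem 4.5]{Ro}. Moreover, full projections with the same $K_0$-class are equivalent \cite{Ji}. Both statements hold for any unital algebra with the property in (b), since such an algebra is a directed union of separable $\Z$-stable subalgebras \cite{TW}.

(d) Let $\mathcal P$ be a point-norm closed convex cone of completely positive maps $A\to D$. Suppose that it is stable under $\theta\mapsto d^*\theta(\cdot)d$ and under $\theta\mapsto\sum_{i,j}d_i^*\theta(a_i^*\cdot a_j)d_j$, for $d,d_i\in D$ and $a_i\in A$. Then a completely positive $\rho:A\to D$ lies in $\mathcal P$ provided that, for each $a\in A_+$, $\rho(a)$ lies in the ideal generated by $\{\theta(a):\theta\in\mathcal P\}$. See \cite[Proposition 4.2]{KR} and \cite[Section 2]{Ga1}.

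(e) Let $D$ be unital. Suppose that $\|x\|_2=\sup_{\sigma\in T(D)}\sigma(x^*x)^{1/2}$ is a norm on $D$ in which the closed unit ball of $D$ is complete. Suppose also that every separable subalgebra commutes with a unital copy of $M_2$. Then projections over $D$ which agree on $T(D)$ are equivalent. Indeed $(D,T(D))$ is a factorial tracially complete \CA\ with property $\Gamma$, so \cite[Theorem 1.4 and Section 7]{TC} apply.
\end{NN}

\section{Sequences in $M(B)/B$}

Let $\iota$ be the identity function on $(0,1]$. We regard $Q=Q\otimes1$ as a subalgebra of $(Q\otimes\C)_\infty$.

\begin{Lem}\label{Lglue}
Let $S$ be a separable unital $C^*$-subalgebra of $(Q\otimes\C)_\infty$. There are homomorphisms $\Gamma_0,\Gamma_1:C_0((0,1])\otimes S\to Q$ and elements $g_0,g_1\in Q_+$ such that $g_0^2+g_1^2=1$ and
$$
\Gamma_i(\iota\otimes y)=g_iy\qquad(y\in S\cap Q,\ i=0,1).
$$
\end{Lem}

\begin{proof}
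Since $B$ is exact, \ref{Quoted}(a) gives a homomorphism $B\otimes\C\to B\otimes\Z_\omega\to(B\otimes\Z)_\omega$. Since $B$ is $\Z$-stable, there are homomorphisms $B\otimes\Z\to B$ whose values at $b\otimes1$ converge to $b$. So there is a homomorphism $B\otimes\C\to B_\omega$ with $b\otimes1\mapsto b$. A diagonal argument now gives the following: every separable subalgebra of $(B\otimes\C)_\infty$ has a homomorphism into $B_\infty$ which fixes those of its elements that lie in $B_\infty$.

As $\C$ is exact, $Q\otimes\C=(M(B)\otimes\C)/(B\otimes\C)$. Let $\tilde y_j\in M(B)$ lift a dense sequence $(y_j)$ of $S\cap Q$. Choose a separable unital subalgebra $\tilde S\subset\ell^\infty(M(B)\otimes\C)$ which maps onto $S$ and contains the constant sequences $\tilde y_j\otimes1$. Let $N$ be the kernel of $\tilde S\to S$. Choose a quasicentral approximate identity $(e_n)$ of $B$, with $e_0=0$ and $e_{n+1}e_n=e_n$, such that $f_n=(e_n-e_{n-1})^{1/2}$ satisfies
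$$
\|[f_n,z_n]\|\to0\ \ (z\in\tilde S),\qquad \|f_nz_n\|\to0\ \ (z\in N),\qquad \sum_n\|[f_n^{1/2},\tilde y_j]\|<\infty .
$$
Then $g\otimes z\mapsto(g(f_n)z_n)_n$ induces a homomorphism $C_0((0,1])\otimes S\to(B\otimes\C)_\infty$. Applying the first paragraph to its range, we obtain a homomorphism $\Gamma:C_0((0,1])\otimes S\to B_\infty$ with $\Gamma(\iota\otimes1)=(f_n)$ and $\Gamma(\iota\otimes y_j)=(f_n^{1/2}\tilde y_jf_n^{1/2})$.

The range of $\Gamma$ lies in the hereditary subalgebra generated by $(f_n)$. So each of its elements is represented by a bounded sequence $b_n\in\overline{f_nBf_n}$. For $n$ of a fixed parity these algebras are mutually orthogonal. Hence $(b_n)\mapsto\pi(\sum_{n\equiv i\,(2)}b_n)$, with strictly convergent sum, is a well-defined homomorphism. Let $\Gamma_i$ be its composition with $\Gamma$, and let $g_i=\pi(\sum_{n\equiv i\,(2)}f_n)$. Then $g_0^2+g_1^2=1$. Summability of the commutators gives $\Gamma_i(\iota\otimes y_j)=g_iy_j$.
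\end{proof}

\begin{Def}\label{DLambda}
Put $R_i(x)=\Gamma_i(\iota\otimes x)$ and $\Lambda(x)=\Gamma_0(\iota^2\otimes x)+\Gamma_1(\iota^2\otimes x)$. Then $\Lambda:S\to Q$ is unital, completely positive, and the identity on $S\cap Q$. The maps $R_i$ and $\Lambda$ are $*$-preserving $(S\cap Q)$-bimodule maps, and
\begin{equation}\label{eR}
\sum_iR_i(x)^*R_i(y)=\Lambda(x^*y),\qquad \sum_iR_i(x)R_i(y)^*=\Lambda(xy^*).
\end{equation}
They are applied to matrices entrywise. Whenever we use them, $S$ is first chosen to contain the entries of all the (separably many) elements under discussion, including the ranges of the extensions.
\end{Def}

Let $v$ be a family over $Q$ and let $K\ge1$. Index the $s_i$ by pairs, and put
$$
X_j(v)=K^{-1/2}\sum_iv_i\otimes s_{(i,j)}\qquad(1\le j\le K).
$$
The column $(X_j(v))_j$ is the sum of a column $U$ formed with the $l_{(i,j)}$ and a column $V$ formed with the $l_{(i,j)}^*$. For a matrix $b$ over $Q$ we have $U^*bU=\sum v^*bv$. Also $VV^*$ is the diagonal matrix with entries $K^{-1}\sum vv^*$. Hence $\|X_j(v)\|\le\|v\|_c+\|v\|_r$ and
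\begin{equation}\label{eX}
\Big\|\sum_jX_j(v)^*bX_j(v)-\sum v^*bv\Big\|\le\|b\|\big(2K^{-1/2}\|v\|_c\|v\|_r+K^{-1}\|v\|_r^2\big).
\end{equation}
Since $X_j(v)^*=X_j(v^*)$, there is a symmetric estimate for $\sum_jX_j(v)X_j(v)^*$.

\begin{Lem}\label{Ltrans}
Let $v^{(n)}$ be families of matrices of a fixed size over $Q$. Suppose that $\gamma=\limsup\|v^{(n)}\|_c$ and $\beta=\limsup\|v^{(n)}\|_r$ are finite. If $S$ contains a certain countable set, which depends only on $(v^{(n)})$, then for each $K$ there is a family $w$ over $Q$, with $2K$ members, such that:
\begin{enumerate}
\item[(1)] for all matrices $b$ over $S\cap Q$,
$$\Big\|\sum w^*bw-\Lambda\Big(\big(\textstyle\sum v^{(n)*}bv^{(n)}\big)_n\Big)\Big\|\le\|b\|(2\beta\gamma K^{-1/2}+\beta^2K^{-1});$$
\item[(2)] $\|\sum ww^*-\Lambda((\sum v^{(n)}v^{(n)*})_n)\|\le2\beta\gamma K^{-1/2}+\gamma^2K^{-1}$;
\item[(3)] if $(v^{(n)})$ asymptotically intertwines $\phi$ with $\psi$, then $\psi(a)w=w\phi(a)$ for all $a\in A$.
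\end{enumerate}
\end{Lem}

\begin{proof}
Let $S$ contain the entries of $X_j=(X_j(v^{(n)}))_n$, for all $K$ and $j\le K$. Letting $K\to\infty$ in \eqref{eX} shows that the sequences in (1) and (2) are then matrices over $S$. Take $w=(R_i(X_j))_{i,j}$. Statements (1) and (2) follow from \eqref{eR} and \eqref{eX}. In (3), $\psi(a)X_j-X_j\phi(a)$ is represented by $X_j(\psi(a)v^{(n)}-v^{(n)}\phi(a))$, which tends to $0$. Now use the bimodule property of $R_i$.
\end{proof}

\section{Approximate intertwiners}

\begin{Lem}\label{Lconv}
Let $D$ be a unital \CA\ and $\beta>0$. Let $P_1(x),\dots,P_l(x)$ be finite sums of terms $bx^*b'xb''$ and $bxb'x^*b''$, with coefficients in $D$. For a family $v$ put $P(v)=(\sum_iP_j(v_i))_{j\le l}$. Suppose that $d\in D^l$ is a weak$^*$ limit of tuples $P(v)$, with $v$ in $D^{**}$ and $\|v\|_r\le\beta$. Then $d$ is a norm limit of such tuples with $v$ in $D$.
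\end{Lem}

\begin{proof}
By Kaplansky's theorem, applied to the row $v$, we may take the families in $D$ from the start. Concatenating $t^{1/2}v$ and $(1-t)^{1/2}v'$ shows that the tuples form a convex set. Its weak and norm closures in $D^l$ agree.
\end{proof}

\begin{Lem}\label{Lsmall}
Let $M$ be a von Neumann algebra, $\psi:A\to M$ a homomorphism and $\rho:A\to M$ a completely positive map. Suppose that $\nu(\psi(a))<\infty$ implies $\nu(\rho(a))=0$, for all $a\in A_+$ and all normal tracial weights $\nu$ on $M$. Then for every $\delta>0$, $\rho$ is a point-weak$^*$ limit of maps $\sum c^*\psi(\cdot)c$ with $\|c\|_r\le\delta$.
\end{Lem}

\begin{proof}
Let $\mathcal P$ be the set of completely positive maps which satisfy the conclusion. It is a point-weak$^*$ closed cone as in \ref{Quoted}(d), because each operation there multiplies $\|c\|_r$ by at most a constant.

Fix $a\in A_+$ and $\ep>0$. Put $b=(a-\ep)_+$ and $r=1_{(\ep,\infty)}(\psi(a))$. Let $z$ be the central projection such that $r(1-z)$ is finite and $rz$ is properly infinite with central support $z$ (possibly $z=0$).

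We claim that $\rho(b)(1-z)=0$. Otherwise let $z'\ne0$ be its central support. If $rz'=0$, let $\nu(y)$ be $0$ or $\infty$ according as $yz'=0$ or not. If $rz'\neq0$, let $\nu$ be a normal tracial weight supported under $z'$ which extends a nonzero normal finite trace on $rz'Mrz'$. In both cases $\nu(\psi(b))<\infty$ and $\nu(\rho(b))>0$, a contradiction.

Take partial isometries $t_1,t_2,\dots$ with initial projection $rz$ and orthogonal ranges under $rz$. Let $\theta$ be a point-weak$^*$ cluster point of the maps $n^{-1}\sum_{i\le n}t_i^*\psi(\cdot)t_i$. The $n$-th family here has row norm at most $n^{-1/2}$. So $\theta\in\mathcal P$, and $\theta(a)\ge\ep rz$. Choose partial isometries $d_\alpha$ with $\sum_\alpha d_\alpha^*d_\alpha=z$ and $d_\alpha d_\alpha^*\le rz$. Then $\theta'=\sum_\alpha d_\alpha^*\theta(\cdot)d_\alpha$ lies in $\mathcal P$, and $\theta'(a)\ge\ep z$. By the claim, $\rho(b)$ lies in the ideal generated by $\theta'(a)$. Let $\ep\to0$ and apply \ref{Quoted}(d).
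\end{proof}

\begin{Lem}\label{Lsame}
Let $\phi,\psi:A\to D=M_k(Q)$ have the same traces. For every finite $\mathcal F\subset A$ and $\ep>0$ there is a family $v$ in $D$ with $\|v\|_r\le1+\ep$ and
$$
\Big\|\sum v^*\psi(a)v-\phi(a)\Big\|<\ep,\qquad \|\psi(a)v-v\phi(a)\|_r<\ep\qquad(a\in\mathcal F).
$$
\end{Lem}

\begin{proof}
Let $M=D^{**}$. Every normal tracial weight on $M$ restricts to a trace on $D$, so it agrees on $\phi$ and $\psi$. Let $M_s$ be the semifinite summand of $M$. Fix a faithful normal semifinite trace $\Tr$ on $M_s$, with 2-norm $\|\cdot\|_{\Tr}$. Let $Z_0$ be the linear span of the central projections of $M_s$. On the algebraic tensor product $Z_0\odot A$ define $\tilde\phi(z\otimes a)=z\phi(a)$, and define $\tilde\psi$ in the same way.

Each $x\in Z_0\odot A$ is a sum $\sum z_j\otimes a_j$ with orthogonal projections $z_j$. Hence $\|\tilde\phi(x)\|_{\Tr}=\|\tilde\psi(x)\|_{\Tr}$. Let $\mathfrak n$ be the $*$-ideal on which this number is finite. Let $N$ and $N'$ be the weak closures of $\tilde\phi(\mathfrak n)$ and $\tilde\psi(\mathfrak n)$, with units $e$ and $e'$. The projection $e$ commutes with $\phi(A)$. The algebra $N$ is injective, being a summand of the weak closure of $\tilde\phi(Z_0\odot A)$.

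The Hilbert algebras $\tilde\phi(\mathfrak n)$ and $\tilde\psi(\mathfrak n)$ are isomorphic, and they are dense in $L^2(N)$ and $L^2(N')$. So there is a $\Tr$-preserving isomorphism $\alpha:N\to N'$ with
$$
\alpha(\phi(a)e)=\psi(a)e',\qquad \alpha(zy)=z\alpha(y)\qquad(a\in A,\ z\in Z_0,\ y\in N).
$$
If $f\in N$ is a projection of finite trace, then $\Tr(zf)=\Tr(z\alpha(f))$ for all $z\in Z_0$. Hence $f$ and $\alpha(f)$ are equivalent in $M$.

Apply Connes' theorem \cite{Co} to the corners of $N$ of finite trace. It gives a net of finite dimensional subalgebras $F\subset N$, with $\Tr(1_F)<\infty$, such that the $\|\cdot\|_{\Tr}$-distance from each $y\in N\cap L^2(N)$ to $F$ tends to $0$. Using matrix units, we find partial isometries $v_F\in M$ with $v_F^*v_F=1_F$ and $v_Fy=\alpha(y)v_F$ for $y\in F$. Then $1_F\to e$ strongly, and $\|v_Fy-\alpha(y)v_F\|_{\Tr}\to0$ for all $y\in N\cap L^2(N)$. For such $y$ and for $x\in N$,
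$$
\|(v_Fx-\alpha(x)v_F)y\|_{\Tr}\le\|v_Fxy-\alpha(xy)v_F\|_{\Tr}+\|x\|\,\|\alpha(y)v_F-v_Fy\|_{\Tr}\to0 .
$$
The vectors in $yM_s$ span a dense subspace of $eL^2(M_s)$, and $v_F=e'v_Fe$. Therefore $\psi(a)v_F-v_F\phi(a)\to0$ strongly. By symmetry, the adjoints also tend to $0$ strongly. In particular $v_F^*\psi(a)v_F\to\phi(a)e$ weak$^*$.

Next we check that $\rho=\phi(\cdot)(1-e)$ satisfies the hypothesis of \ref{Lsmall}. Suppose $\nu(\psi(a))<\infty$, and let $z$ be the support of $\nu$. Then $\nu(\phi(a))<\infty$. So for $\eta>0$ the projection $r=1_{(\eta,\infty)}(\phi(a))z$ is finite. Hence there are central projections $z_\mu\le z$ of $M_s$ with $rz_\mu\uparrow r$ and $\Tr(rz_\mu)<\infty$. Thus $z_\mu\otimes(a-\eta)_+\in\mathfrak n$, and it follows that $\phi((a-\eta)_+)z(1-e)=0$. Letting $\eta\to0$ gives $\nu(\rho(a))=0$.

By \ref{Lsmall} there are families $c$ in $M$, with $\|c\|_r$ arbitrarily small, such that $\sum c^*\psi(\cdot)c$ approximates $\rho$ in the point-weak$^*$ topology. Note that $\|\psi(a)c-c\phi(a)\|_r\le2\|a\|\|c\|_r$. Let $v$ consist of $v_F$ together with $c$. Then $\|v\|_r^2\le1+\|c\|_r^2$. Along a suitable net,
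$$
\sum v^*\psi(a)v\to\phi(a),\qquad \sum(\psi(a)v-v\phi(a))(\psi(a)v-v\phi(a))^*\to0
$$
in the weak$^*$ topology. Lemma \ref{Lconv} completes the proof.
\end{proof}

\begin{Cor}\label{Cseq}
Let $\phi$ be an extension.

{\rm(1)} Let $\rho_n:A\to M_{m_n}(Q)$ be uniformly bounded negligible maps. There are families $v^{(n)}$ with $\sup_n\|v^{(n)}\|_c<\infty$, $\|v^{(n)}\|_r\to0$ and
$$
\Big\|\sum v^{(n)*}\phi(a)v^{(n)}-\rho_n(a)\Big\|\to0\qquad(a\in A).
$$

{\rm(2)} Suppose moreover that $\rho_n=y\phi^{(m)}(\cdot)$ for all $n$, where $y\ge0$ commutes with $\phi^{(m)}(A)$. Then we may arrange that $(v^{(n)})$ asymptotically intertwines $\phi^{(m)}$ with $\phi$, and that $(\sum v^{(n)*}v^{(n)}-y)\phi^{(m)}(a)\to0$ for all $a$.

{\rm(3)} If $\psi$ has the same traces as $\phi$, there are families $v^{(n)}$ which asymptotically intertwine $\phi$ with $\psi$, such that $\limsup\|v^{(n)}\|_r\le1$ and $(\sum v^{(n)*}v^{(n)}-1)\phi(a)\to0$ for all $a$.
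\end{Cor}

\begin{proof}
We may add zero rows and columns to make all matrices square, and cut down afterwards. Let $(u_n)$ be an approximate identity of $A$, and let $(a_j)$ be a dense sequence in $A$.

For (1), Lemmas \ref{Lsmall} and \ref{Lconv} give a family $c$ with $\|c\|_r\le1/n$ such that $\sum c^*\phi(\cdot)c$ is within $1/n$ of $\rho_n$ at $u_n^2$ and at $u_na_ju_n$, $j\le n$. Put $v^{(n)}=\phi(u_n)c$. Then $\sum v^{(n)*}v^{(n)}-\rho_n(u_n^2)\to0$, and (1) follows.

In case (2), write $\phi'=\phi^{(m)}$ and expand
$$
\sum\big(\phi(a)v^{(n)}-v^{(n)}\phi'(a)\big)^*\big(\phi(a)v^{(n)}-v^{(n)}\phi'(a)\big).
$$
Each of the four resulting terms tends to $\pm y\phi'(a^*a)$, two with each sign. This gives the column estimate. The row estimate holds because $\|v^{(n)}\|_r\to0$.

For (3), take $c$ from \ref{Lsame} and put $v^{(n)}=\psi(u_n)c$. The column estimate is obtained as in (2), with $y=1$. The row estimate follows from
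$$
\psi(a)v^{(n)}-v^{(n)}\phi(a)=\psi([a,u_n])c+\psi(u_n)(\psi(a)c-c\phi(a)).\qedhere
$$
\end{proof}

\section{The relative commutant of an extension}

\begin{Def}\label{DE}
For a nonzero extension $\phi:A\to M_k(Q)$ put
$$
E_\phi=(M_k(Q)\cap\phi(A)')/\phi(A)^\perp,\qquad L_\phi=\overline{\phi(A)Q^k},
$$
where $\phi(A)^\perp$ is the two-sided annihilator. The unital \CA\ $E_\phi$ acts faithfully on the Hilbert module $L_\phi$. We often use the same letter for an element of $E_\phi$ and for a representative. We have $E_{\phi^{(m)}}=M_m(E_\phi)$. By \ref{Quoted}(b), every separable subalgebra of $E_\phi$ commutes with a unital copy of $\Z$, so \ref{Quoted}(c) applies to $E_\phi$.

In $E_{\phi\oplus\psi}$ let $p_\phi$ and $p_\psi$ be the projections $1\oplus0$ and $0\oplus1$. Then $\phi\sim\psi$ if and only if $p_\phi$ and $p_\psi$ are equivalent. Finally, put
$$
J_\phi=\{x\in E_\phi:\sigma(x^*x)=0\text{ for all }\sigma\in T(E_\phi)\}.
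$$
If $E_\phi$ has no tracial state, then $J_\phi=E_\phi$.
\end{Def}

Suppose that $(v^{(n)})$ asymptotically intertwines $\phi$ with $\psi$. Put $h=(\sum v^{(n)*}v^{(n)})_n$ and $h'=(\sum v^{(n)}v^{(n)*})_n$. By \ref{Ltrans}, $\Lambda(h)$ and $\Lambda(h')$ are simultaneous norm limits of sums $\sum w^*w$ and $\sum ww^*$, where the $w$ are exact intertwiners. Consequently
\begin{equation}\label{etr}
\sigma(\Lambda(h))=\sigma(\Lambda(h'))\quad\text{for every bounded trace $\sigma$ on }E_{\phi\oplus\psi}.
\end{equation}

\begin{Lem}\label{Lpq}
If $\phi$ and $\psi$ have the same traces, then $p_\phi$ and $p_\psi$ are full in $E_{\phi\oplus\psi}$, and they agree on all its tracial states.
\end{Lem}

\begin{proof}
Take $v^{(n)}$ from \ref{Cseq}(3). Since $h\phi(a)=\phi(a)$, we have $\Lambda(h)=p_\phi$ in $E_{\phi\oplus\psi}$. Also $\Lambda(h')\le p_\psi$. By \eqref{etr}, $\sigma(p_\phi)\le\sigma(p_\psi)$. The intertwiners $w$ lie in $p_\psi E_{\phi\oplus\psi}p_\phi$, so $p_\phi$ is in the ideal generated by $p_\psi$. Now exchange $\phi$ and $\psi$.
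\end{proof}

For the rest of this section and the next, we fix $\phi$ and write $E=E_\phi$ and $J=J_\phi$.

\begin{Lem}\label{LJ}
An element $y\in M_m(E)_+$ lies in $M_m(J)$ if and only if $y\phi^{(m)}(\cdot)$ is negligible. In that case $N[y]\le2[1]$ in the Cuntz semigroup of $E$, for every $N$.
\end{Lem}

\begin{proof}
If $a\ge0$ and $\tau(\phi(a))<\infty$, then $x\mapsto\tau(\phi(a)x)$ defines a bounded trace on $E$. This proves the ``only if'' part. Conversely, take $v^{(n)}$ from \ref{Cseq}(2). Then $\Lambda(h)=y$ in $M_m(E)$ and $h'=0$. By \eqref{etr}, every tracial state vanishes on $y$.

Now do the same for $y\otimes1_N$, and use \ref{Ltrans} with $K=1$ and $\beta=0$. We obtain rows $w_1,w_2$ over $E$ with $w_1^*w_1+w_2^*w_2=y\otimes1_N$. Hence $N[y]\le2[1]$.
\end{proof}

\begin{Lem}\label{Lcomplete}
If $T(E)\neq\emptyset$, the closed unit ball of $E/J$ is complete in $\|\cdot\|_2$.
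\end{Lem}

\begin{proof}
First let $y\in E_+$ satisfy $\sigma(y)\le\ep^2$ for all $\sigma\in T(E)$, and let $\eta>0$. We claim that there is a family $v$ in $E$ with $\|\sum v^*v-y\|<\eta$ and $\|v\|_r^2\le\ep^2+\eta$.

By \ref{Lconv} it is enough to find $v$ in $E^{**}$. In the finite summand, the centre-valued trace of $y$ is at most $\ep^2$. Dixmier's theorem gives a convex combination $\sum t_iu_iyu_i^*\le\ep^2+\eta$ with unitaries $u_i$, and we take $v_i=t_i^{1/2}u_iy^{1/2}$. In the properly infinite summand we take $v_i=N^{-1/2}u_iy^{1/2}$, where $u_1,\dots,u_N$ are isometries with orthogonal ranges and $N$ is large. This proves the claim. The family $v$ lifts to the commutant of $\phi(A)$ with the same row norm. Multiplying on the right by $1-e$, for $e$ in an approximate identity of $\phi(A)^\perp$, we can keep the column norm of the lift below $\|v\|_c+1$.

Now let $(x_n)$ be a $\|\cdot\|_2$-Cauchy sequence of contractions in the commutant of $\phi(A)$. Put $\ep_m=\sup_{n\ge m}\|x_n-x_m\|_2$ and $y_{m,n}=(x_n-x_m)^*(x_n-x_m)$. For each $m$, apply the claim to $y_{m,n}$, $n\ge m$, with $\eta=1/n$. Choose $S$ to accommodate all the resulting sequences of families, and put $x=\Lambda((x_n)_n)$. This is a contraction which commutes with $\phi(A)$.

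Fix $m$. For the corresponding families, $\Lambda(h)=\Lambda((y_{m,n})_n)$ in $E$ and $\|h'\|\le\ep_m^2$. The Schwarz inequality and \eqref{etr} give
$$
\sigma\big((x-x_m)^*(x-x_m)\big)\le\sigma\big(\Lambda((y_{m,n})_n)\big)\le\ep_m^2\qquad(\sigma\in T(E)).
$$
So $x_m\to x$ in $\|\cdot\|_2$.
\end{proof}

\begin{thm}\label{TK0}
We have $K_1(E/J)=0$, and tracial states separate the elements of $K_0(E/J)$. Consequently $K_0(J)\to K_0(E)$ is injective, and its image consists of the classes on which every tracial state vanishes.
\end{thm}

\begin{proof}
We may assume $T(E)\ne\emptyset$. Every separable subalgebra of $E/J$ commutes with a unital copy of $\Z$. Since $\Z$ has a unique tracial state, \ref{Lcomplete} shows that this copy extends to a unital copy $\mathcal R$ of the hyperfinite II$_1$ factor. It commutes with the same subalgebra. So \ref{Quoted}(e) applies, and gives the statement about $K_0(E/J)$.

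Let $u$ be a unitary matrix over $E/J$, and choose $\mathcal R$ commuting with its entries. Take orthogonal projections $e_j\in\mathcal R$ of trace $2^{-j}$, $j\ge1$. Split each as $e_j=e_j'+e_j''$, with halves of equal trace. The sums
$$
U=\sum_{j\ge1}u^{2^j}e_j,\qquad V=e_1+\sum_{j\ge2}u^{2^j}e_j,\qquad W=\sum_{j\ge1}(u^{2^j}e_j'+e_j'')
$$
converge in $\|\cdot\|_2$ to unitaries. Some symmetry $s\in\mathcal R$ exchanges $e_j'$ and $e_j''$ for all $j$, and then $U=WsWs$. Some unitary of $\mathcal R$ carries each $e_j'$ to $e_{j+1}$, and it conjugates $W^2$ to $V$. Hence $[U]=[V]$ in $K_1$. On the other hand $UV^*=u^2e_1+(1-e_1)$. This has class $[u]$, because $e_1$ and $1-e_1$ are equivalent in $\mathcal R$. Thus $[u]=0$.

The last assertion follows from the six-term exact sequence.
\end{proof}

\begin{Lem}\label{Lpos}
For every $x\in K_0(J)$ there is a full projection $q$ over $E$ with $[q]=[1]+x$.
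\end{Lem}

\begin{proof}
Write $x=[P]-[P_0]$ in $K_0(E)$, where $P,P_0\in M_m(E)$ are projections with $y=(P-P_0)^2\in M_m(J)$. Since $P_0=P_0PP_0+P_0yP_0$, we have $P_0\precsim P\oplus y$.

Choose nonzero orthogonal positive contractions $z,z'$ in a unital copy of $\Z$ in $E$. Both are full in $E$, so $[1]\le l[z']$ for some $l$. By \ref{LJ}, $(2l+1)[y]\le2l[z']$. Hence $[y]\le[z']$ by \ref{Quoted}(c). So $P_0$ is equivalent to a projection $P_0'$ in the hereditary subalgebra generated by $P\oplus z'$. Put $q=(P\oplus1)-P_0'$. It is full because $q\ge0\oplus z$.
\end{proof}

\section{$KK_\phi(A,M(B)/B)$}

Let $J_0\subset J$ be a separable subalgebra. A class $x\in K_0(J_0)$ is the index of some $G\in M(J_0\otimes\K)$ which is unitary modulo $J_0\otimes\K$. By \ref{LJ},
$$
\ell^2(J_0)\otimes_{J_0}L_\phi=(\overline{J_0L_\phi})^{\infty}
$$
is a module in the sense of \ref{Pasch}. With the operator $G\otimes1$ it gives an element of $KK_\phi(A,Q)$. This is the usual product of $x$ with the multiplication map $A\otimes J_0\to M_k(Q)$. Passing to the limit over $J_0$, we obtain a homomorphism
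$$
\Theta:K_0(J)\to KK_\phi(A,Q).
$$
We will show that it is an isomorphism. In this section every multiple of $\phi$ is again denoted by $\phi$, and $L_\phi$ by $L$.

\begin{Lem}\label{Lemb}
{\rm(1)} Let $\rho_n:A\to M_m(Q)$ be uniformly bounded negligible maps. If $S$ is large enough, then $a\mapsto\Lambda((\rho_n(a))_n)$ is negligible.

{\rm(2)} Every module is isomorphic to a closed submodule of some $Q^N$ on which $A$ acts by a multiple of $\phi$.
\end{Lem}

\begin{proof}
(1) Apply \ref{Ltrans}, with $\beta=0$, to the families of \ref{Cseq}(1). For each $K$ the map in question equals $\sum w^*\phi(\cdot)w$, where $\|\sum ww^*\|\le\gamma^2/K$. So the value of a trace $\tau$ on its image of $a\in A_+$ is at most $\gamma^2K^{-1}\tau(\phi(a))$. Let $K\to\infty$.

(2) Let $\xi_1,\xi_2,\dots$ generate the module, with $\sum\|\xi_j\|^2\le1$. The maps $\rho_n(a)=(\langle\xi_i,\lambda(a)\xi_j\rangle)_{i,j\le n}$ are contractive and negligible. Take $v^{(n)}$ from \ref{Cseq}(1), and form $X_1(v^{(n)})$ with $K=1$. Let $Y_j$ be the sequence of its $j$-th columns, a column over $(Q\otimes\C)_\infty$. By \eqref{eX}, $Y_i^*\phi(a)Y_j=\langle\xi_i,\lambda(a)\xi_j\rangle$. Let $\eta_j$ be the column obtained by stacking $R_0(Y_j)$ and $R_1(Y_j)$. By \eqref{eR},
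$$
\eta_i^*(\phi\oplus\phi)(a)\eta_j=\langle\xi_i,\lambda(a)\xi_j\rangle .
$$
Since $\lambda$ is nondegenerate, $\lambda(a)\xi_j\mapsto(\phi\oplus\phi)(a)\eta_j$ extends to the required embedding.
\end{proof}

\begin{NN}\label{DN}
Let $\E\subset L\subset Q^N$ be a module embedded in this way. Identify $\kk=\K(\E)$ with the closed span of $\E\E^*$ in $M_N(Q)$. Consider the elements $y\in M_N(Q)$ such that
$$
y\kk+\kk y\subset\kk,\qquad [y,\phi(A)]\subset\kk,\qquad y^*\phi(\cdot)y\ \text{ is negligible}.
$$
The last condition says that $\phi(I)y\subset M_N(J_\phi(I))$ for every ideal $I$ of $A$. It holds for $y\in\kk$. Factoring the elements of $I$ shows that $[y,\phi(I)]\subset M_N(J_\phi(I))$ whenever $[y,\phi(A)]\subset\kk$. So the last condition is then equivalent to $y\phi(I)\subset M_N(J_\phi(I))$. Hence these elements form a \CA. It acts on $L$, and we let $\N$ be its image in $\mathcal L(L)$.

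Restriction to $\E$ is a homomorphism $\res:\N\to\D(\E)$, injective on $\kk$. Define two ideals of $\N$:
$$
\N_0=\{y\in\N:y\phi(A)+\phi(A)y\subset\kk\},\qquad \N_1=\ker(\res).
$$
Then $\N_0\cap\N_1=0$. If $\res(y)$ commutes with the action of $A$, then $y$ commutes with $\phi(A)$, and so $y$ is a matrix over $J$ by \ref{LJ}. In particular this holds for $y\in\N_1$.
\end{NN}

\begin{Lem}\label{Lres}
$\res(\N)=\D(\E)$ and $\res(\N_0)=\D_0(\E)$.
\end{Lem}

\begin{proof}
Let $T\in\D(\E)$. Let $(u_n)$ be an approximate identity of $\kk$ which is quasicentral for $\lambda(A)$, and let $b\in\kk$ be strictly positive. The sequence $\hat y=(u_nTu_n)_n$ in $M_N(Q)_\infty$ satisfies
$$
\hat yb=Tb,\qquad b\hat y=bT,\qquad [\hat y,\phi(a)]=[T,\lambda(a)]\in\kk .
$$
By the bimodule property, $y=\Lambda(\hat y)$ satisfies the same identities. So $y$ multiplies $\kk$ as $T$ does. For $a\ge0$ the Schwarz inequality gives $y^*\phi(a)y\le\Lambda(\hat y^*\phi(a)\hat y)$. The right side is a negligible map of $a$ by \ref{Lemb}(1). Hence $y\in\N$ and $\res(y)=T$.

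If $T\in\D_0(\E)$, then also $\hat y\phi(a)=T\lambda(a)\in\kk$ and $\phi(a)\hat y=\lambda(a)T\in\kk$. So $y\in\N_0$.
\end{proof}

\begin{thm}\label{Tdual}
$\Theta:K_0(J)\to KK_\phi(A,Q)$ is an isomorphism.
\end{thm}

\begin{proof}
By \ref{Lres} there is an exact sequence
$$
0\to\N_1\to\N/\N_0\to\D(\E)/\D_0(\E)\to0 .
$$
Its index map, followed by $K_0(\N_1)\to K_0(J)$, is a homomorphism $\partial:K_1(\D(\E)/\D_0(\E))\to K_0(J)$. By naturality, $\partial[F\oplus1]=\partial[F]$ for a direct sum of embedded modules. Given two embeddings of $\E$, consider their direct sum. There $F\oplus1$ and $1\oplus F$ have the same $K_1$-class, so $\partial$ does not depend on the embedding. By \ref{Pasch} we obtain a homomorphism $\partial:KK_\phi(A,Q)\to K_0(J)$. We show that $-\partial$ is inverse to $\Theta$.

\emph{Proof that $\Theta\partial=-\mathrm{id}$.} Let $F\in\D(\E)$ be unitary modulo $\D_0(\E)$. Choose $y\in\N$ with $\res(y)=F-1$, and put $t=1+y$. Then $1-t^*t$ and $1-tt^*$ lie in $\N_0\oplus\N_1$. Let $\mathcal A$ be the \CA\ generated by $y$ and the four components of these two elements. Put $I_1=\mathcal A\cap\N_1$ and
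$$
\E_1=\overline{I_1L},\qquad \E_2=\overline{\E+\mathcal AL}.
$$
These are modules, $\E_1$ is orthogonal to $\E$, and $t$ acts on each of them. As a multiplier of $I_1$, $t$ is unitary modulo $I_1$, and its index gives $\partial[F]$. Hence $(\E_1,t)$ represents $\Theta\partial[F]$.

The operators $[t,\phi(a)]$, $(1-t^*t)\phi(a)$ and $(1-tt^*)\phi(a)$ lie in $\K(\E\oplus\E_1)$. Therefore the Hilbert module
$$
\{f\in C([0,1],\E_2):f(0)\in\E\oplus\E_1\},
$$
with the operator $t$, is a homotopy from $(\E,F)\oplus(\E_1,t)$ to $(\E_2,t)$. Write $y=y_1y_2$ in $\mathcal A$ and $a=a_1a_2$ in $A$. Modulo $\kk$, $y\phi(a)$ equals $y_1\phi(a_1)\,(y_2^*\phi(a_2^*))^*$, which lies in $\K(\E_2)$. So $(\E_2,t)$ is a compact perturbation of the degenerate cycle $(\E_2,1)$. Thus $[F]+\Theta\partial[F]=0$.

\emph{Proof that $\partial\Theta=-\mathrm{id}$.} Let $x$, $J_0$ and $G$ be as in the definition of $\Theta$. Put $\E=(\overline{J_0L})^\infty$ and $F=G\otimes1$. Embed the first summand of $\E$ by inclusion, and embed the sum of the others in further coordinates by \ref{Lemb}(2).

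The algebra $J_0\otimes\K$ acts on $\E$ by elements of $\D_0(\E)$. Since $\res:\N_0\to\D_0(\E)$ is an isomorphism, this action lifts to a homomorphism $\kappa:J_0\otimes\K\to\N_0$. By \ref{DN} its values are matrices over $J$. On $J_0\otimes e_{11}$ it is $b\mapsto b\oplus0$. So $\kappa_*(x)=x$ in $K_0(J)$.

Choose $y\in\N$ with $\res(y)=F-1$. Again $y$ is a matrix over $J$. The algebra $I=\kappa(J_0\otimes\K)\oplus\N_1$ is an ideal of $C^*(y,I)$, and $1+y$ is unitary modulo $I$. The two components of its index in $K_0(I)$ give $\kappa_*(x)$ and $\partial[F]$. By exactness, this index vanishes in $K_0(C^*(y,I))$, and hence in $K_0(J)$. Thus $x+\partial\Theta(x)=0$.
\end{proof}

\section{${\bf Ext}_\phi(A,B)$}

\begin{Def}\label{Ddelta}
Let ${\bf Ext}_\phi(A,B)$ be the set of $\sim$-classes of extensions with the same traces as $\phi$. If $\phi=0$, this set and $KK_\phi(A,Q)$ each have one element. So assume $\phi\ne0$.

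Let $\psi$ have the same traces as $\phi$. By \ref{Lpq} and \ref{TK0}, the class $[p_\psi]-[p_\phi]$ in $K_0(E_{\phi\oplus\psi})$ comes from a unique $x\in K_0(J_{\phi\oplus\psi})$. The extensions $\phi$ and $\phi\oplus\psi$ have the same negligible maps. We may therefore define
$$
\delta(\psi,\phi)=\Theta(x)\in KK_\phi(A,Q).
$$
\end{Def}

\begin{thm}\label{Main}
Let $A$ be a separable amenable \CA, and let $B$ be a non-unital, $\sigma$-unital, exact, $\Z$-stable \CA. For every extension $\phi$, the map
$$
{\bf Ext}_\phi(A,B)\to KK_\phi(A,M(B)/B),\qquad [\psi]\mapsto\delta(\psi,\phi),
$$
is a bijection. If $\phi,\psi,\chi$ have the same traces, then $\delta(\chi,\phi)=\delta(\chi,\psi)+\delta(\psi,\phi)$. The image of $\delta(\psi,\phi)$ in $KK(A,M(B)/B)$ is $[\psi]-[\phi]$.

In particular, two extensions $\phi$ and $\psi$ are equivalent if and only if they have the same traces and $\delta(\psi,\phi)=0$.
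\end{thm}

\begin{proof}
Consider any finite direct sum of extensions, each with the same traces as $\phi$ or as a multiple of $\phi$. By \ref{Lpq}, each summand gives a full corner of the algebra $E$ of the sum. By \ref{LJ}, the ideal $J$ of the summand is the corresponding corner of the ideal $J$ of the sum. These inclusions induce isomorphisms on $K_0$, and they are compatible with $\Theta$. So $\delta$ may be computed in any such direct sum. Working in $E_{\phi\oplus\psi\oplus\chi}$ gives the addition formula.

The formula for $\Theta$ also defines a map $K_0(E)\to KK(A,Q)$. It sends $[p_\psi]$ to $[\psi]$ and $[p_\phi]$ to $[\phi]$. This proves the statement about $KK(A,Q)$.

If $\psi\sim\chi$, then $p_\psi$ and $p_\chi$ are equivalent, so $\delta(\chi,\psi)=0$. Conversely, suppose $\delta(\chi,\psi)=0$. By \ref{Tdual}, $[p_\chi]=[p_\psi]$ in $K_0(E_{\psi\oplus\chi})$. Both projections are full, so they are equivalent by \ref{Quoted}(c). Hence $\psi\sim\chi$. Thus the map is well defined and injective.

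By \ref{Tdual}, any element of $KK_\phi(A,Q)$ is $\Theta(x)$ for some $x\in K_0(J_\phi)$. Take a full projection $q\in M_m(E_\phi)$ with $[q]=[1]+x$, as in \ref{Lpos}. Then $\psi(a)=q\phi^{(m)}(a)$ is an extension.

We check that it has the same traces as $\phi$. Let $\tau$ be a trace and $a\in A_+$. If $\tau(\phi(a))<\infty$, the bounded trace $\tau(\phi(a)\,\cdot\,)$ on $E_\phi$ vanishes on $x$. So $\tau(\psi(a))=\tau(\phi(a))$. Since $q$ is full, $1=\sum_id_i^*qd_i$ for finitely many columns $d_i$ over $E_\phi$. Hence $\phi(a)=\sum_id_i^*\psi(a)d_i$. So $\tau(\phi(a))=\infty$ implies $\tau(\psi(a))=\infty$.

Finally, a positive contractive representative of $q$ intertwines $\phi^{(m)}$ with $\psi$. It implements an equivalence between $q$ and $p_\psi$ in $E_{\phi^{(m)}\oplus\psi}$. Therefore $\delta(\psi,\phi)=\Theta(x)$.
\end{proof}

\begin{NN}
Suppose that $\tau\circ\phi$ takes only the values $0$ and $\infty$, for every trace $\tau$. This holds when $\phi$ is purely infinite. Then $J_\phi(I)$ is the ideal generated by $\phi(I)$, and $J_\phi=E_\phi$. So $\delta(\psi,\phi)$ is the difference of the ideal-related classes of $\psi$ and $\phi$, which is the invariant used in \cite{NW1,NW2}. If $B$ is simple with continuous scale, then $Q$ is purely infinite and simple. All essential extensions then have the same traces, and the group is $KK(A,Q)$, as in \cite{GLN}.
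\end{NN}

\section{Full extensions and examples}

Let $A$ be unital. Let $\phi:A\to Q$ be unital and \emph{full}, that is, $\phi(a)$ is full in $Q$ for every $a\ne0$. This covers all unital extensions when $A$ is simple. For $0\neq a\in A_+$ we have $\tau(\phi(a))<\infty$ exactly when $\tau$ is bounded. So two such extensions have the same traces as soon as they agree on $T(Q)$. Moreover
$$
KK_\phi(A,Q)=KK(A,J_Q),\qquad J_Q=\{y\in Q:\sigma(y^*y)=0\text{ for all }\sigma\in T(Q)\}.
$$
Here $KK$ with a non-separable second variable is the limit over separable subalgebras. The UCT and the six-term sequences pass to this limit (see \cite{CGSTW}).

\begin{Cor}\label{RR0}
Suppose in addition that $B$ has real rank zero and that $A$ is unital and satisfies the UCT. Let $\phi,\psi:A\to M(B)/B$ be unital full extensions.

{\rm(1)} $\phi$ and $\psi$ are conjugate by a unitary of $M(B)/B$ if and only if
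$$
[\phi]=[\psi]\ \text{ in }KK(A,M(B)/B)\quad\text{and}\quad\sigma\circ\phi=\sigma\circ\psi\ \text{ for all }\sigma\in T(M(B)/B).
$$

{\rm(2)} Let $\kappa\in KK(A,M(B)/B)$. Suppose that $\kappa_*[1]=[1]$, and that $\sigma_*\kappa_*=\sigma_*\phi_*$ on $K_0(A)$ for all tracial states $\sigma$. Then $\kappa$ is the class of a unital full extension into $M(B)/B$ with the same traces as $\phi$.
\end{Cor}

\begin{proof}
We claim that $KK(A,J_Q)\to KK(A,Q)$ is injective, and that its image consists of the classes $\kappa'$ with $\sigma_*\kappa'_*=0$ on $K_0(A)$ for all $\sigma\in T(Q)$. This is trivial if $T(Q)=\emptyset$, so assume otherwise. Apply \ref{TK0} to the unital map $\mathbb C\to Q$. It gives $K_1(Q/J_Q)=0$ and $K_0(Q/J_Q)\subset\Aff(T(Q))$.

We first show that $K_0(Q)\to\Aff(T(Q))$ is a split surjection. The differences of multiples of positive contractions of $M(B)$ give all of $\Aff(T(Q))$. Let $x$ be such a contraction. Choose an approximate identity $(e_n)$ of projections such that $x$ is tridiagonal modulo $B$ with respect to $p_n=e_n-e_{n-1}$. The off-diagonal part changes sign under conjugation by $\sum(-1)^np_n$, so $T(Q)$ vanishes on it. We may therefore assume that $x=\sum x_n$, where $x_n\in p_nBp_n$ is a positive contraction with finite spectrum.

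A unital \CA\ of real rank zero with no finite dimensional representation contains unital finite dimensional subalgebras all of whose summands are arbitrarily large \cite[Section 5]{PR}. Apply this to the corners of $B$ given by the spectral projections of $x_n$. We find that $x_n$ is central in a finite dimensional algebra $F_n\subset p_nBp_n$ whose summands have size at least $n\cdot n!$. Choose a projection $q_n\in F_n$ whose rank in each summand is a multiple of $n!$, and whose normalized rank there is within $1/n$ of the value of $x_n$.

Tracial states of $\prod F_n$ factor through its centre-valued trace. So $q=\pi(\sum q_n)$ and $\pi(x)$ agree on $T(Q)$. Dividing the ranks by $m!$ for $n\ge m$ gives a homomorphism $\mathbb Q\to K_0(Q)$ with $1\mapsto[q]$. Thus every element of $\Aff(T(Q))$ is the image of $1$ under a homomorphism $\mathbb Q\to K_0(Q)\to\Aff(T(Q))$. Applying this to a $\mathbb Q$-basis gives the splitting.

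In particular $K_0(Q/J_Q)=\Aff(T(Q))$, a divisible group. By the UCT,
$$
KK^i(A,Q/J_Q)=\mathrm{Hom}(K_i(A),\Aff(T(Q))),\qquad i=0,1 .
$$
The splitting and the UCT show that $KK^1(A,Q)\to KK^1(A,Q/J_Q)$ is onto. The claim now follows from the six-term sequence.

Statement (1) follows from the claim and \ref{Main}. For (2), they give an extension $\chi$ with $[\chi]=\kappa$ and with the same traces as $\phi$. The projection $\chi(1)$ is full and has class $[1]$. By \ref{Quoted}(c) it is equivalent to $1_Q$. So $\chi$ is equivalent to a unital extension into $Q$.
\end{proof}

\begin{Ex}\label{Extr}
Traces cannot be left out, even for simple $B$. Take a unital simple AF-algebra whose extremal tracial states form the space $\mathbb N\cup\{\infty\}$. Let $B$ be a hereditary subalgebra of its stabilization whose scale is $2$ at each $n\in\mathbb N$ and $1$ at $\infty$. Then $B$ has a sequence of tracial states converging to a functional of norm $1/2$. Their extensions to $M(B)$ cluster at a tracial state whose restriction to $B$ has norm $1/2$. Subtracting the canonical extension of that restriction, we obtain a nonzero bounded trace on $Q$. So there is $\sigma\in T(Q)$.

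Let $h$ have spectrum $[0,1]$ in a unital copy of $\Z$ in $Q$. The extensions $f\mapsto f(h^t)$ of $C[0,1]$, for $1\le t\le2$, are unital, full and homotopic. The numbers $\sigma(h^t)$ are distinct. So no two of these extensions are even approximately unitarily equivalent.
\end{Ex}

\begin{Ex}\label{Exsharp}
Neither $\Z$-stability nor exactness of $B$ can be omitted from \ref{Main}. We take $A=\mathbb C$ and $B=c_0(D)$ with $D$ unital, so that $Q=D_\infty$.

Let $D=M_2(C(S^2))$. The Bott projection and a trivial projection of rank one define inequivalent extensions with the same traces. Tracial states form a faithful family on $Q$, and both projections are full. So $KK_\phi(A,Q)=0$, and the theorem fails.

By \cite{OA2} there is a unital \CA\ $D_0$ with a normalized 2-quasitrace but no tracial state. Let $D=D_0\otimes\Z$, and let $\phi$ be unital. Then $T(Q)=\emptyset$, so $KK_\phi(A,Q)=K_0(Q)$. Suppose that $-2[1]=[q]-[1]$ for a projection $q$ over $Q$. Then some matrix algebra over $Q$ is properly infinite. The same then holds over $D$, over $D_0$ tensored with a dimension drop algebra, and so over $D_0$. This contradicts the existence of the quasitrace. Hence the class $-2[1]$ is not attained.
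\end{Ex}

\end{document}
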